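\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\capa}{\mathrm{cap}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Giant components in the vacant set of random interlacements\\ at the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\footnotetext{MSC2020: Primary 60K35, 82B43.}
\footnotetext{Keywords: Random interlacement; vacant set; critical percolation; giant component; decoupling.}

\begin{abstract}
We study the vacant set of random interlacements on $\Z^d$, in all dimensions $d\geq 3$, at its critical level $u_*$.
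We prove that
(1) for every $\rho>0$, the probability that a box of radius $r$ contains a vacant component with $\rho r^d$ vertices stays bounded away from one as $r\to\infty$, and
(2) the same holds when the volume of the box is replaced by the expected number of its vertices that satisfy any given increasing condition of range $r$, such as being connected to distance $r$.
Together with the known sharpness of the phase transition, this shows that large boxes contain a giant vacant component with high probability if and only if $u<u_*$.
Whether the vacant set has an infinite component at $u_*$ is not decided here.
\end{abstract}

\section{Introduction}

Random interlacements, constructed by Sznitman \cite{Sz}, form a Poisson cloud of doubly infinite random walk paths on $\Z^d$, $d\geq3$, with an intensity $u>0$ called the level.
The set covered by the paths is connected at every level, and R\'ath and Sapozhnikov \cite{RS} found how many paths are needed to join two of its points.
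Its complement, the vacant set, has a percolation transition at a level $u_*\in(0,\infty)$, see \cite{Sz,SS}.
Both sides of the transition are now well understood, through the work of Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira \cite{DGRST} and of Goswami, Rodriguez and Shulzhenko \cite{GRS}.

Those results do not apply at $u_*$ itself.
There the vacant set has at most one infinite component \cite{Te1}, and it is expected to have none.
For Bernoulli percolation the corresponding conjecture was recently proved, first in \cite{Le} through the reduction of Kozma and Nitzan \cite{KN}, and then by other methods in \cite{Fe,WY}.
These proofs use the independence between a cluster and the configuration outside it.
The vacant set has no such property, and its correlations decay only like $|x|^{2-d}$.

In this paper we show that the giant component, which occupies a positive fraction of every large box when $u<u_*$, is no longer present with high probability at $u_*$.
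As far as we know, this has not been published in any dimension.

\subsection{The model}

We write $\P_u$ for the law of the interlacement point process at level $u$, and $\V$ for the set of vertices visited by none of its trajectories.
Components of subsets of $\Z^d$ are taken for nearest-neighbor adjacency, and
\[
u_*=\inf\{u>0~:~\P_u(\V\mbox{ has an infinite component})=0\}.
\]
An event is \emph{determined by} $A\subset\Z^d$ if it depends only on $\V\cap A$.
It is \emph{increasing} if it is preserved when vertices are added to $\V$, and \emph{decreasing} if its complement is increasing.
We use the following properties. Properties (1)--(3) are from \cite{Sz}, and (4) is Theorem~3.1 in \cite{Te2}.
\begin{itemize}
\item[(1)] For a finite set $A$, the trajectories that visit $A$, observed from their first visit on, form a Poisson process with intensity $u\sum_x e_A(x)P_x$.
Here $P_x$ is the law of simple random walk from $x$, and $e_A$ is the equilibrium measure \eqref{eq:eq}.
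\item[(2)] The law of $\V$ is invariant and ergodic under the translations of $\Z^d$.
\item[(3)] The vacant sets $\V^u$ at all levels can be coupled so that $\V^v\subset\V^u$ for $u\leq v$.
\item[(4)] (FKG inequality.) Decreasing events are positively correlated under $\P_u$.
\end{itemize}

\subsection{The result}

Let $B(r)=[-r,r]^d\cap\Z^d$, and let $M(r)$ be the number of vertices in the largest component of $\V\cap B(r)$.

\begin{theorem}\label{thm:giant}
Let $d\geq3$. For every $\rho>0$,
\begin{equation}\label{eq:main}
\liminf_{r\to\infty}\P_{u_*}\left(M(r)<\rho r^d\right)>0,
\end{equation}
and $\P_{u_*}$-almost surely $\liminf_{r\to\infty}M(r)/r^d=0$.
Moreover, for $u>0$,
\begin{equation}\label{eq:iff}
\lim_{r\to\infty}\P_u\left(M(r)\geq\rho r^d\right)=1\mbox{ for some }\rho>0
\qquad\Longleftrightarrow\qquad u<u_*.
\end{equation}
\end{theorem}

The implication from right to left in \eqref{eq:iff} follows from \cite{DGRST}. The new statements are those at $u_*$.

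We deduce Theorem~\ref{thm:giant} from a bound that measures components on their own scale and holds in a window around $u_*$.
Let $\Gamma$ be an increasing event determined by $B(r)$.
Call a vertex $y$ \emph{marked} if $\Gamma$ occurs for the translated set $\V-y$.
Let $M_\Gamma(r)$ be the largest number of marked vertices in a component of $\V\cap B(r)$, with $M_\Gamma(r)=0$ if $\V\cap B(r)$ is empty.

\begin{theorem}\label{thm:marked}
Let $d\geq3$, $\rho\in(0,1]$ and $K\geq0$.
There exist $\delta>0$ and $r_0$, depending only on $d,\rho,K$, such that for all $r\geq r_0$, all $u\geq u_*-Kr^{-(d-2)/2}$, and all increasing events $\Gamma$ determined by $B(r)$ with $\P_u(\Gamma)>0$,
\[
\P_u\left(M_\Gamma(r)<\rho\,\P_u(\Gamma)\,r^d\right)\geq\delta.
\]
\end{theorem}

\begin{remark}
The main example is the event $\Gamma$ that the origin is joined by a vacant path to distance $r$.
Then $r^d\,\P_{u_*}(\Gamma)$ is the size that hyperscaling predicts for the largest critical component in low dimensions.
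Theorem~\ref{thm:marked} says that no component reaches a fixed fraction of this number of marked vertices with probability close to one.
This has content whether or not $\V$ percolates at $u_*$.
For Bernoulli percolation in the plane, lower bounds of this kind are due to van den Berg and Conijn \cite{BC}; see also \cite{BCKS}.
The width $r^{-(d-2)/2}$ of the window corresponds to the correlation length exponent $2/(d-2)$ that the argument of Weinrib and Halperin \cite{WH} predicts for $d<6$.
\end{remark}

\begin{remark}\label{rem:open}
Theorem~\ref{thm:giant} falls short of the conjecture that $\V$ has no infinite component at $u_*$.
We also do not prove that the probability in \eqref{eq:main} tends to one, as the conjecture would imply.
By \eqref{eq:iff}, the conjecture is equivalent to the assertion that an infinite component always produces a giant one.
The theorem does exclude an infinite component with supercritical geometry.
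Indeed, the ball of radius $r$ around $x$ for the graph distance of $\V$ is a connected subset of $B(r+|x|)$.
So at $u_*$, almost surely, the volume of this ball divided by $r^d$ has limit inferior zero for every $x\in\V$, and no shape theorem as in \cite{DRS} can hold.
\end{remark}

The idea of the proof of Theorem~\ref{thm:marked} is as follows.
Call a component of a box of radius $r$ heavy if it contains $\rho\,\P_u(\Gamma)r^d$ marked vertices, and suppose that one exists with probability close to one.
We want to build an infinite component at a slightly higher level.
The usual way would be to show that the heavy component is unique, and we have no means of doing so.
However, there is room for only boundedly many disjoint heavy components.
Among a bounded number of shifted boxes, two must therefore have heavy components that meet.
By the square-root trick, there is a deterministic shift for which this happens with probability close to one.

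We now discard the heavy components that have no such partner, and repeat the argument with those that remain, in each of four directions in turn.
At every stage some component survives with high probability.
The expected number of survivors is bounded and decreases, so there is a long stretch of stages during which, typically, nothing is discarded.
At the start of that stretch, \emph{every} survivor extends far in each of the four directions and ends in another survivor.
This property replaces uniqueness in a renormalization argument.

The resulting events are not monotone, and we can raise the level only by order $r^{-(d-2)/2}$.
The decoupling inequalities of \cite{Sz2,PT} need monotone events and a larger change of level.
We therefore prove an inequality for arbitrary events with no change of level (Proposition~\ref{p:dec}).
It is modelled on the consequences of Gaussian hypercontractivity; see \cite{Mu} for related Gaussian inequalities.
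The closest result for interlacements is the covariance bound of \cite{BGP}.
The square-root trick and the planar renormalization are classical, and the use of a density bound to force large components to meet appears in \cite{DRS}.

The paper is organized as follows.
Section~\ref{sec:notation} contains notation and standard estimates.
In Section~\ref{sec:good} we carry out the discarding procedure, using only translation invariance and the FKG inequality.
In Section~\ref{sec:dec} we prove the decoupling inequality and deduce the two theorems.

\section{Notation and facts about capacity and hitting probabilities}\label{sec:notation}

We write $|x|$ for the maximum norm, $B(x,r)=x+B(r)$, and $|S|$ for the cardinality of a set $S$.
The positive constants $c$ and $C$ depend only on $d$ and may change from line to line.
We identify $\Z^2$ with the plane spanned by the first two coordinate vectors $\ee_1,\ee_2$.

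Let $X$ be simple random walk, and let $H_A$ be its entrance time in a finite set $A$.
The equilibrium measure, the capacity and the normalized equilibrium measure of $A$ are
\begin{equation}\label{eq:eq}
e_A(x)=P_x(X_t\notin A\mbox{ for all }t\geq1)\,\mathbf 1_{\{x\in A\}},\qquad
\capa(A)=\sum_xe_A(x),\qquad \widetilde e_A=\frac{e_A}{\capa(A)}.
\end{equation}
We put $h_A(y,z)=P_y(H_A<\infty,\ X_{H_A}=z)$.
The following facts are in Section~6.5 of \cite{LL}; see in particular Proposition~6.5.4 there.
For integers $L\geq1$,
\begin{equation}\label{eq:capball}
cL^{d-2}\leq\capa(B(L))\leq CL^{d-2}.
\end{equation}
There is an integer $\gamma=\gamma(d)\geq2$ such that, for $A=B(L)$, $|y|>\gamma L$ and $z\in A$,
\begin{equation}\label{eq:hit}
P_y(H_A<\infty)\leq\frac12,\qquad
c\left(\frac{L}{|y|}\right)^{d-2}\widetilde e_A(z)\leq h_A(y,z)\leq C\left(\frac{L}{|y|}\right)^{d-2}\widetilde e_A(z).
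\end{equation}

\begin{lemma}\label{l:level}
If an event $F$ is determined by a finite set $A$, then for all $u,v>0$,
\[
\P_v(F)\leq\P_u(F)^{1/2}\exp\left(\frac{(v-u)^2\capa(A)}{2u}\right).
\]
\end{lemma}
\begin{proof}
By property (1), the law at level $v$ of the trajectories that visit $A$ has density $(v/u)^{N_A}e^{-(v-u)\capa(A)}$ with respect to their law at level $u$, where $N_A$ is their number.
The second moment of this density under $\P_u$ is $\exp((v-u)^2\capa(A)/u)$.
Apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorem~\ref{thm:marked}: construction of good sites}\label{sec:good}

Given an integer $D\geq1$ and an event $G$, we call a site $y\in\Z^2$ \emph{good} if $G$ occurs for $\V-Dy$, and \emph{bad} otherwise.
The aim of this section is the following proposition.

\begin{proposition}\label{p:good}
Let $\rho\in(0,1]$, $\varepsilon>0$ and $m=\lceil 2\cdot5^d/\rho\rceil$.
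There is $\delta_0=\delta_0(d,\rho,\varepsilon)>0$ with the following property.
Let $r\geq m$ and $v>0$, let $\Gamma$ be an increasing event determined by $B(r)$, and let $n>0$ satisfy
\begin{equation}\label{eq:hyp}
n\geq\rho\,\P_v(\Gamma)\,r^d\qquad\mbox{and}\qquad\P_v(M_\Gamma(r)<n)\leq\delta_0.
\end{equation}
Then there are an integer $D\geq r$ and an event $G$ determined by $B(2D)$ such that
\begin{itemize}
\item[(i)] $\P_v(G^c)\leq\varepsilon$;
\item[(ii)] if $\Z^2$ contains an infinite self-avoiding nearest-neighbor path of good sites, then $\V$ has an infinite component.
\end{itemize}
\end{proposition}

Throughout the section we fix $r,v,\Gamma,n$ as in the proposition.
The value of $\delta_0$ is chosen in Section~\ref{sec:stab}.
Put $t=\lfloor r/m\rfloor$, so that $r/(2m)\leq t\leq r/m$.

\subsection{Discarding heavy components}

\begin{definition}
For $x\in\Z^d$, let $\cC_0(x)$ be the family of components of $\V\cap B(x,r)$ that contain at least $n$ marked vertices.
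Given deterministic vectors $z_0,z_1,\ldots\in B(r)$, define recursively
\[
\cC_{k+1}(x)=\left\{X\in\cC_k(x)~:~X\cap Y\neq\emptyset\mbox{ for some }Y\in\cC_k(x+z_k)\right\}.
\]
\end{definition}

These families decrease with $k$ and commute with translations.
Two further properties follow by induction on $k$.
\begin{itemize}
\item[(a)] The family $\cC_k(x)$ depends only on $\V\cap B(x,(k+2)r)$.
\item[(b)] Let $\V\subset\V'$. If $X$ belongs to $\cC_k(x)$ for $\V$, then the component of $\V'\cap B(x,r)$ containing $X$ belongs to $\cC_k(x)$ for $\V'$.
\end{itemize}
For $k=0$, (b) holds because $\Gamma$ is increasing.
For the induction step, note that two components that meet still meet after both are enlarged.

Let
\[
q_k=\P_v(\cC_k(0)=\emptyset),\qquad \chi(q)=\big(2(m+1)q\big)^{\frac{2}{m(m+1)}}.
\]
By \eqref{eq:hyp}, $q_0\leq\delta_0$.
The next lemma shows that the vectors $z_k$ can be chosen so that some component survives.

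\begin{lemma}\label{l:step}
Suppose that $z_0,\ldots,z_{k-1}$ have been chosen, and let $\ee\in\{\pm\ee_1,\pm\ee_2\}$.
There is $a\in\{1,\ldots,m\}$ such that the choice $z_k=at\ee$ gives $q_{k+1}\leq\chi(q_k)$.
\end{lemma}
\begin{proof}
Let $Z$ be the number of marked vertices in $B(2r)$.
By \eqref{eq:hyp},
\[
\E_vZ\leq5^dr^d\,\P_v(\Gamma)\leq mn/2.
\]
So the decreasing event $\{Z\leq mn\}$ has probability at least $1/2$.

For $0\leq i<j\leq m$, let $\Omega_{ij}$ be the event that no member of $\cC_k(it\ee)$ meets a member of $\cC_k(jt\ee)$.
By (b), it is decreasing.
By translation invariance, $\P_v(\Omega_{ij})=\P_v(\Omega_{0,j-i})$.

Suppose that all the events $\Omega_{ij}$ occur and that the $m+1$ families $\cC_k(it\ee)$ are all nonempty.
Taking one member from each family gives $m+1$ disjoint subsets of $B(2r)$, each with at least $n$ marked vertices.
Hence $Z>mn$.
It follows from this and the FKG inequality that
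\[
\frac12\prod_{i<j}\P_v(\Omega_{ij})
\leq\P_v\Big(\{Z\leq mn\}\cap\bigcap_{i<j}\Omega_{ij}\Big)
\leq(m+1)q_k.
\]
The product has $m(m+1)/2$ factors, so $\P_v(\Omega_{0,a})\leq\chi(q_k)$ for some $a\in\{1,\ldots,m\}$.
If $z_k=at\ee$, then $\Omega_{0,a}$ is exactly the event $\{\cC_{k+1}(0)=\emptyset\}$.
\end{proof}

From now on, the vectors $z_k$ are chosen by Lemma~\ref{l:step}, with $\ee$ running periodically through $\ee_1,-\ee_1,\ee_2,-\ee_2$.
For $k\geq1$, put
\[
J_k=6k\,(m+1)!,\qquad D_k=J_kt,\qquad\Phi(k)=k+4mJ_k.
\]
Note that $\Phi$ depends only on $m$, and that
\begin{equation}\label{eq:D}
D_k\geq3kr\geq(k+2)r.
\end{equation}

\begin{lemma}\label{l:travel}
Let $k\geq1$, $x\in\Z^d$ and $\ee\in\{\pm\ee_1,\pm\ee_2\}$.
Every $X\in\cC_{\Phi(k)}(x)$ is connected in $\V\cap B(x,2D_k)$ to a member of $\cC_k(x+D_k\ee)$.
\end{lemma}
\begin{proof}
Among the indices $k\leq i<\Phi(k)$, exactly $mJ_k$ correspond to the direction $\ee$.
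So there is $a\in\{1,\ldots,m\}$ such that $z_i=at\ee$ for at least $J_k$ of them.
The number $J=J_k/a$ is an integer.
Choose indices $\Phi(k)>i_1>\cdots>i_J\geq k$ with $z_{i_l}=at\ee$ for all $l$.

Put $X_0=X$. Since the families decrease, $X_0\in\cC_{i_1+1}(x)$.
By definition, $X_0$ then meets some $X_1\in\cC_{i_1}(x+at\ee)$.
If $J\geq2$, then $X_1\in\cC_{i_2+1}(x+at\ee)$, and we can continue.
We obtain sets $X_l\in\cC_{i_l}(x+lat\ee)$, $1\leq l\leq J$, each of which meets the previous one.
Their union with $X_0$ is a connected subset of $\V\cap B(x,D_k+r)$, and $X_J\in\cC_k(x+D_k\ee)$.
\end{proof}

\subsection{A stage at which nothing is discarded}\label{sec:stab}

\begin{proof}[Proof of Proposition~\ref{p:good}]
Let $I=\lceil2m/\varepsilon\rceil$, and define $k_0=1$ and $k_{i+1}=\Phi(k_i)$.
The function $\chi$ is increasing and continuous, and $\chi(0)=0$.
Choose $\delta_0>0$ so small that the $k_I$-th iterate of $\chi$ maps $\delta_0$ to at most $\varepsilon/2$.
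This choice depends only on $d,\rho,\varepsilon$.
By Lemma~\ref{l:step},
\begin{equation}\label{eq:survive}
q_k\leq q_{k_I}\leq\varepsilon/2\qquad\mbox{for all }k\leq k_I.
\end{equation}

Let $b_k=\E_v|\cC_k(0)|$. This sequence is nonnegative and nonincreasing.
The members of $\cC_0(0)$ are disjoint subsets of $B(r)$ with at least $n$ marked vertices each, so
\[
b_0\leq(2r+1)^d\,\P_v(\Gamma)/n\leq3^d/\rho\leq m.
\]
Hence there is $i<I$ such that $k=k_i$ satisfies $b_k-b_{\Phi(k)}\leq m/I\leq\varepsilon/2$.
Since $\cC_{\Phi(k)}(0)\subset\cC_k(0)$, this gives
\begin{equation}\label{eq:stable}
\P_v\left(\cC_{\Phi(k)}(0)\neq\cC_k(0)\right)\leq\varepsilon/2.
\end{equation}

Fix this $k$ and put $D=D_k$.
Let $G$ be the event that $\cC_k(0)\neq\emptyset$ and that, for every $X\in\cC_k(0)$ and every $\ee\in\{\pm\ee_1,\pm\ee_2\}$, the set $X$ is connected in $\V\cap B(2D)$ to a member of $\cC_k(D\ee)$.
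By (a) and \eqref{eq:D}, $G$ is determined by $B(2D)$.
By Lemma~\ref{l:travel}, $G$ occurs whenever $\cC_k(0)=\cC_{\Phi(k)}(0)\neq\emptyset$.
So (i) follows from \eqref{eq:survive} and \eqref{eq:stable}.

For (ii), let $y_0,y_1,\ldots$ be an infinite self-avoiding nearest-neighbor path of good sites, and pick $X_0\in\cC_k(Dy_0)$.
Since $y_j$ is good, every $X_j\in\cC_k(Dy_j)$ is connected in $\V$ to some $X_{j+1}\in\cC_k(Dy_{j+1})$.
The component of $\V$ containing $X_0$ thus meets all the boxes $B(Dy_j,r)$, and is infinite.
\end{proof}

\section{Proof of Theorem~\ref{thm:marked}: percolation of good sites}\label{sec:dec}

The main step of this section is the following inequality.

\begin{proposition}\label{p:dec}
There exist an integer $\ell\geq1$ and a constant $C_1$, depending only on $d$, with the following property.
Let $u>0$, $L\geq1$, $|x_1-x_2|\geq\ell L$ and $p\in(0,1]$.
If, for $i=1,2$, the event $A_i$ is determined by $B(x_i,L)$ and $\P_u(A_i)\leq p$, then
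\[
\P_u(A_1\cap A_2)\leq12\,p^{5/4}+\frac{C_1}{uL^{d-2}}.
\]
\end{proposition}

In Section~\ref{sec:two} we show that the traces left by a single trajectory in the two boxes are only weakly dependent.
In Section~\ref{sec:cond} we use this to bound the second moment of the conditional density of the configuration in one box, given the other, and we prove Proposition~\ref{p:dec}.
Section~\ref{sec:ren} contains the renormalization and the proofs of the theorems.

\subsection{Trajectories that visit two boxes}\label{sec:two}

Write $B_i=B(x_i,L)$ and $N=u\,\capa(B(L))$, and let $\nu$ be the intensity measure of the trajectories at level $u$.
The \emph{trace} of a trajectory in $B_i$ is the set of vertices of $B_i$ that it visits.
For nonempty $S\subset B_i$, let $\nu_i(S)$ be the $\nu$-measure of the trajectories whose trace in $B_i$ is $S$.
Let $\mathcal T_i$ be the finite set of those $S$ with $\nu_i(S)>0$.
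Each $\nu_i$ has total mass $N$.

For $S\in\mathcal T_1$ and $T\in\mathcal T_2$, define $\varphi_S(T)$ by
\[
\nu(\mbox{the trace in $B_1$ is $S$ and the trace in $B_2$ is $T$})=\varphi_S(T)\,\nu_1(S)\,\nu_2(T).
\]
For functions on $\mathcal T_2$, we use the bilinear form $\langle f,g\rangle=\sum_Tf(T)g(T)\nu_2(T)$.
For real $f$, we put $\|f\|^2=\langle f,f\rangle$.

\begin{lemma}\label{l:kernel}
If $\ell=\ell(d)$ is large enough and $|x_1-x_2|\geq\ell L$, then
\[
\sum_{S\in\mathcal T_1}\|\varphi_S\|^2\nu_1(S)\leq\frac1{256}
\qquad\mbox{and}\qquad
\sum_{S\in\mathcal T_1}\|\varphi_S\|^4\nu_1(S)\leq\frac CN.
\]
\end{lemma}
\begin{proof}
Take $\ell\geq4\gamma$, and let $U_i=B(x_i,\gamma L)$.
The successive excursions of a trajectory from $B_i$ are its pieces that start at an entrance in $B_i$ and end at the next exit from $U_i$.
They determine its trace in $B_i$.
For an excursion $\omega$, let $\omega^-$ and $\omega^+$ be its first and last vertices, and let $w(\omega)$ be $(2d)^{-1}$ raised to its number of steps.
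Let $\nu_1[\alpha]$ be the $\nu$-measure of the trajectories whose sequence of excursions from $B_1$ is $\alpha=(\alpha_1,\ldots,\alpha_a)$.
By property (1) and the strong Markov property,
\begin{equation}\label{eq:exc}
\nu_1[\alpha]=u\,e_{B_1}(\alpha_1^-)\ \prod_{j=1}^aw(\alpha_j)\ \prod_{j=1}^{a-1}h_{B_1}(\alpha_j^+,\alpha_{j+1}^-)\ \ P_{\alpha_a^+}(H_{B_1}=\infty).
\end{equation}
Define $\nu_2[\beta]$ in the same way for a sequence $\beta=(\beta_1,\ldots,\beta_b)$ of excursions from $B_2$.

Let $\nu_{12}[\alpha,\beta]$ be the measure of the trajectories that have both sequences.
It is a sum over the ways of interleaving $\alpha$ and $\beta$.
Each term is the expression \eqref{eq:exc} for the interleaved sequence, with $B_1\cup B_2$ in place of $B_1$.
Consider an interleaving that switches between the boxes $j\geq1$ times.
We compare its term with $\nu_1[\alpha]\nu_2[\beta]$ factor by factor, using that $e_{B_1\cup B_2}\leq e_{B_i}$ and $h_{B_1\cup B_2}(y,\cdot)\leq h_{B_i}(y,\cdot)$ on $B_i$.
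\begin{itemize}
\item The factors $w$ agree.
\item The factor for the very first entrance, and the factor for any passage between two consecutive excursions from the same box, are at most the corresponding factors of $\nu_1[\alpha]\nu_2[\beta]$.
\item A switch that enters $B_i$ at $z$ starts at distance at least $\ell L/2$ from $x_i$.
By \eqref{eq:hit}, it contributes at most $C\ell^{2-d}\,\widetilde e_{B_i}(z)$.
For the first switch, the corresponding factor of $\nu_1[\alpha]\nu_2[\beta]$ is $ue_{B_i}(z)=N\widetilde e_{B_i}(z)$.
For each later switch it is $h_{B_i}(y,z)$ with $|y-x_i|=\gamma L+1$, which is at least $c\,\widetilde e_{B_i}(z)$.
\item The final escape probability is at most $1$, while the two escape probabilities in $\nu_1[\alpha]\nu_2[\beta]$ are each at least $1/2$.
\end{itemize}
So the term is at most $4N^{-1}\kappa^j\,\nu_1[\alpha]\nu_2[\beta]$, where $\kappa=C\ell^{2-d}$.
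There are at most $2\binom{a+b-1}{j}$ interleavings with $j$ switches.
With $\psi(a)=a(1+\kappa)^a$, we get
\begin{equation}\label{eq:ratio}
\nu_{12}[\alpha,\beta]\leq\frac8N\left((1+\kappa)^{a+b-1}-1\right)\nu_1[\alpha]\nu_2[\beta]
\leq\frac{16\kappa}N\,\psi(a)\psi(b)\,\nu_1[\alpha]\nu_2[\beta].
\end{equation}

Let $\psi_i(S)$ be the $\nu$-average of $\psi(\mbox{number of excursions from }B_i)$ over the trajectories with trace $S$ in $B_i$.
Summing \eqref{eq:ratio} over the sequences with given traces yields
\[
\varphi_S(T)\leq16\kappa N^{-1}\psi_1(S)\psi_2(T).
\]
By \eqref{eq:hit}, the trajectories with at least $a$ excursions from $B_i$ have measure at most $2^{1-a}N$.
If $\kappa\leq1/10$, then $(1+\kappa)^4<3/2$, and Jensen's inequality gives $\sum_S\psi_i(S)^4\nu_i(S)\leq CN$.
The same bound holds with the exponent $2$, since $\psi_i\geq1$.
Hence $\|\varphi_S\|^2\leq C\kappa^2\psi_1(S)^2/N$.
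The two sums in the lemma are therefore at most $C\kappa^2$ and $C/N$, and it remains to take $\ell$ large.
\end{proof}

\subsection{The conditional law in the second box}\label{sec:cond}

We fix $\ell$ as in Lemma~\ref{l:kernel}.
Let $(S_i)$ be the list of traces in $B_1$ of the trajectories that visit $B_1$.
It is a Poisson process with intensity $\nu_1$.
Put
\[
\overline\varphi=\sum_{S\in\mathcal T_1}\nu_1(S)\varphi_S,\qquad
\Delta=\sum_i\varphi_{S_i}-\overline\varphi,\qquad
\Sigma=\sum_i\|\varphi_{S_i}\|^2.
\]

\begin{lemma}\label{l:cond}
Let $A_2$ be determined by $B_2$. On the event $\{\Sigma\leq1/4\}$,
\[
\P_u\left(A_2\mid(S_i)\right)\leq2^{1/4}\,e^{\|\Delta\|^2}\,\P_u(A_2)^{1/2}.
\]
\end{lemma}
\begin{proof}
For $T\in\mathcal T_2$, let $n_T$ be the number of trajectories with trace $T$ in $B_2$.
The event $A_2$ is a function of $\mathbf n=(n_T)$.
The law $P$ of $\mathbf n$ is the product of Poisson laws with means $\nu_2(T)$.
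Let $Q$ be its conditional law given $(S_i)$.
By the Cauchy--Schwarz inequality, it suffices to prove that
\begin{equation}\label{eq:chi}
\sum_{\mathbf n}\frac{Q(\mathbf n)^2}{P(\mathbf n)}\leq\sqrt2\,e^{2\|\Delta\|^2}.
\end{equation}

Under $Q$, the trajectories that visit $B_1$ behave independently, and the $i$-th one has trace $T$ in $B_2$ with probability $\varphi_{S_i}(T)\nu_2(T)$.
The trajectories that avoid $B_1$ contribute independent Poisson variables with means $(1-\overline\varphi(T))\nu_2(T)$.
So the generating function $\Psi(z)=\sum_{\mathbf n}Q(\mathbf n)\prod_Tz_T^{n_T}$ is entire, and for $f:\mathcal T_2\to\mathbb C$,
\begin{equation}\label{eq:gen}
F(f):=e^{-\langle1,f\rangle}\Psi(1+f)=e^{-\langle\overline\varphi,f\rangle}\prod_i\left(1+\langle\varphi_{S_i},f\rangle\right).
\end{equation}

We use a classical identity, the Bargmann isometry for Poisson variables.
Let $\xi_T$, $T\in\mathcal T_2$, be independent complex Gaussian variables with densities $\pi^{-1}\nu_2(T)e^{-\nu_2(T)|z|^2}$, and write $\mathrm E$ for the expectation over auxiliary variables.
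Since $|f|^2+2\,\mathrm{Re}f=|1+f|^2-1$, a change of variables gives $\mathrm E|F(\xi)|^2=e^N\,\mathrm E|\Psi(\xi)|^2$.
Distinct monomials in $\xi$ are orthogonal, and $\mathrm E|\xi_T|^{2j}=j!/\nu_2(T)^j$.
Therefore
\begin{equation}\label{eq:barg}
\mathrm E|F(\xi)|^2=e^N\sum_{\mathbf n}Q(\mathbf n)^2\prod_T\frac{n_T!}{\nu_2(T)^{n_T}}=\sum_{\mathbf n}\frac{Q(\mathbf n)^2}{P(\mathbf n)}.
\end{equation}

From \eqref{eq:gen} and the inequality $|1+z|^2\leq\exp(2\,\mathrm{Re}\,z+|z|^2)$, we get
\[
|F(\xi)|^2\leq\exp\Big(2\,\mathrm{Re}\langle\Delta,\xi\rangle+\sum_i|\langle\varphi_{S_i},\xi\rangle|^2\Big).
\]
The variable $\mathrm{Re}\langle\Delta,\xi\rangle$ is centered Gaussian with variance $\|\Delta\|^2/2$, so
\[
\mathrm E\exp\left(4\,\mathrm{Re}\langle\Delta,\xi\rangle\right)=e^{4\|\Delta\|^2}.
\]
The variable $|\langle\varphi_{S_i},\xi\rangle|^2$ is exponential with mean $\|\varphi_{S_i}\|^2$.
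Jensen's inequality with the weights $\|\varphi_{S_i}\|^2/\Sigma$ gives
\[
\mathrm E\exp\Big(2\sum_i|\langle\varphi_{S_i},\xi\rangle|^2\Big)\leq\frac1{1-2\Sigma}\leq2.
\]
These two bounds, the Cauchy--Schwarz inequality and \eqref{eq:barg} prove \eqref{eq:chi}.
\end{proof}

\begin{lemma}\label{l:tail}
We have $\P_u(\Sigma>1/4)\leq C/N$, and for all $s\geq0$,
\[
\P_u\left(\|\Delta\|>s+1\right)\leq3e^{-16s^2}+C/N.
\]
\end{lemma}
\begin{proof}
Take an independent copy of the list $(S_i)$, with corresponding variables $\Delta'$ and $\Sigma'$.
By Lemma~\ref{l:kernel}, $\Sigma^+=\Sigma+\Sigma'$ has mean at most $1/128$ and variance at most $C/N$.
Hence $\P_u(\Sigma^+>1/64)\leq C/N$, which proves the first claim.

Let $(S_j^+)$ be the superposition of the two lists.
Given the superposition, $\Delta-\Delta'$ has the law of $\sum_j\sigma_j\varphi_{S_j^+}$, where the $\sigma_j$ are independent uniform signs.
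Let $g$ be a standard real Gaussian vector for the scalar product $\langle\cdot,\cdot\rangle$.
We use $\cosh y\leq e^{y^2/2}$, and then Jensen's inequality as in the previous proof.
On $\{\Sigma^+\leq1/64\}$, this gives
\begin{align*}
\mathrm E\exp\Big(16\Big\|\sum_j\sigma_j\varphi_{S_j^+}\Big\|^2\Big)
&=\mathrm E\exp\Big(\sqrt{32}\sum_j\sigma_j\langle\varphi_{S_j^+},g\rangle\Big)\\
&\leq\mathrm E\exp\Big(16\sum_j\langle\varphi_{S_j^+},g\rangle^2\Big)
\leq(1-32\Sigma^+)^{-1/2}\leq\sqrt2.
\end{align*}
Hence $\P_u(\|\Delta-\Delta'\|>s)\leq\sqrt2\,e^{-16s^2}+C/N$.
Finally, $\E_u\|\Delta'\|^2=\sum_S\|\varphi_S\|^2\nu_1(S)\leq1/256$, so $\|\Delta'\|\leq1$ with probability at least $1/2$.
By independence, $\P_u(\|\Delta\|>s+1)\leq2\,\P_u(\|\Delta-\Delta'\|>s)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:dec}]
Define $s\geq0$ by $s^2=\frac18\log(1/p)$.
On $\{\Sigma\leq1/4,\ \|\Delta\|\leq s+1\}$ we have $\|\Delta\|^2\leq2s^2+2$, and Lemma~\ref{l:cond} gives
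\[
\P_u(A_2\mid(S_i))\leq2^{1/4}e^2\,p^{-1/4}p^{1/2}\leq9p^{1/4}.
\]
The event $A_1$ is a function of $(S_i)$.
By Lemma~\ref{l:tail},
\[
\P_u(A_1\cap A_2)\leq9p^{5/4}+3p^2+C/N.
\]
The result follows from \eqref{eq:capball}.
\end{proof}

\subsection{Renormalization}\label{sec:ren}

\begin{lemma}\label{l:ren}
There exist $\varepsilon_0>0$ and $C_0$, depending only on $d$, with the following property.
Suppose that $vD^{d-2}\geq C_0$, and that $G$ is determined by $B(2D)$ and satisfies $\P_v(G^c)\leq\varepsilon_0$.
Then, with positive $\P_v$-probability, $\Z^2$ contains an infinite self-avoiding nearest-neighbor path of good sites.
\end{lemma}
\begin{proof}
Put
\[
\lambda=4\ell,\qquad\eta=(3072\lambda^3)^{-4},\qquad\varepsilon_0=\eta/25,\qquad C_0=256\lambda^3C_1/\eta.
\]
A $*$-path in $\Z^2$ is a path whose steps have maximum norm one.
For $x\in\Z^2$ and $R\geq1$, let $A(x,R)$ be the event that a $*$-path of bad sites joins $\{y:|y-x|\leq R\}$ to $\{y:|y-x|=2R\}$.
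This event is determined by $B(Dx,4DR)$.
We claim that $p_j=\P_v(A(0,\lambda^j))$ satisfies
\begin{equation}\label{eq:pj}
p_j\leq\eta\lambda^{-j}\qquad\mbox{for all }j\geq0.
\end{equation}

For $j=0$, we have $p_0\leq25\varepsilon_0=\eta$.
Assume the bound for $j$, and put $R=\lambda^j$.
A path realizing $A(0,\lambda R)$ passes within distance $R$ of points $x_1,x_2\in R\Z^2$ with $|x_1|=\lambda R$ and $|x_2|=2\lambda R$.
It then realizes both $A(x_1,R)$ and $A(x_2,R)$.
There are $128\lambda^2$ possible pairs, and each satisfies $|Dx_1-Dx_2|\geq\ell\cdot4DR$.
Proposition~\ref{p:dec} with $L=4DR$ gives
\[
p_{j+1}\leq128\lambda^2\Big(12\,(\eta\lambda^{-j})^{5/4}+\frac{C_1}{C_0}\lambda^{-j}\Big)\leq\eta\lambda^{-j-1}.
\]
This proves \eqref{eq:pj}.

Suppose that no infinite self-avoiding path of good sites starts at the origin.
By planar duality, either the origin is bad, or it is surrounded by a $*$-circuit of bad sites.
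So either one of the $25$ sites of norm at most $2$ is bad, or there is such a circuit whose maximal norm lies in $[3\lambda^j,3\lambda^{j+1})$ for some $j\geq0$.
In the second case, the circuit contains a site of maximal norm and another site at distance more than $3\lambda^j$ from it.
It therefore realizes $A(x,\lambda^j)$ for some $x\in\lambda^j\Z^2$ with $|x|\leq3\lambda^{j+1}$.
By \eqref{eq:pj}, the two cases together have probability at most $\eta+2(6\lambda+1)^2\eta<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:marked}]
Let $m$ and $\delta_0$ be given by Proposition~\ref{p:good} with $\varepsilon=\varepsilon_0$.
Choose $r_0\geq m$ such that $Kr_0^{-(d-2)/2}\leq u_*/2$ and $u_*r_0^{d-2}\geq C_0$.
Let $r,u,\Gamma$ be as in the theorem, and put
\[
n=\rho\,\P_u(\Gamma)\,r^d,\qquad v=u+(K+1)r^{-(d-2)/2}.
\]
Then $u\geq u_*/2$ and $v>u_*$.
Since $\Gamma$ is increasing, property (3) gives $n\geq\rho\,\P_v(\Gamma)r^d$.

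Suppose that $\P_u(M_\Gamma(r)<n)<\delta$.
This event is determined by $B(2r)$, so Lemma~\ref{l:level} and \eqref{eq:capball} give
\[
\P_v(M_\Gamma(r)<n)\leq\delta^{1/2}\exp\left(C(K+1)^2/u_*\right).
\]
Choose $\delta=\delta(d,\rho,K)$ so that the right-hand side equals $\delta_0$.
Then \eqref{eq:hyp} holds, and Proposition~\ref{p:good} provides $D\geq r$ and $G$.
Since $vD^{d-2}\geq C_0$, Lemma~\ref{l:ren} and part (ii) of that proposition show that $\V$ has an infinite component with positive $\P_v$-probability.
This contradicts $v>u_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:giant}]
We may assume $\rho\leq1$.
Apply Theorem~\ref{thm:marked} with $K=0$, taking for $\Gamma$ the sure event.
Then $M_\Gamma(r)=M(r)$, and we obtain
\[
\liminf_{r\to\infty}\P_u(M(r)<\rho r^d)>0\qquad\mbox{for every }u\geq u_*.
\]
This proves \eqref{eq:main} and the implication from left to right in \eqref{eq:iff}.

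Let $\Lambda=\liminf_rM(r)/r^d$.
Since $B(r-|x|)\subset B(x,r)\subset B(r+|x|)$, the variable $\Lambda$ is invariant under translations.
By property (2), it is almost surely constant.
By \eqref{eq:main} and Fatou's lemma, $\P_{u_*}(\Lambda\leq\rho)>0$ for every $\rho>0$.
So $\Lambda=0$ almost surely at level $u_*$.

Finally, let $u<u'<u_*$, and use the coupling of property (3).
By Theorem~1.2 in \cite{DGRST}, with probability tending to one, any two components of $\V^{u'}\cap B(r)$ of diameter at least $r/10$ are connected in $\V^u\cap B(2r)$.
On this event, all the vertices of $B(r/2)$ that lie in an infinite component of $\V^{u'}$ belong to a single component of $\V^u\cap B(2r)$.
By the ergodic theorem, their number divided by $r^d$ converges almost surely to a positive constant.
Since $M$ is nondecreasing, this proves the implication from right to left in \eqref{eq:iff}.
\end{proof}

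\end{document}
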